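\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage[hmargin=3cm,vmargin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Q}{\mathbb{Q}}

\title{Reducts of Free Homogeneous Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\vspace*{-15mm}
\begin{abstract}
The generic digraph is the Fra\"{i}ss\'{e} limit of a free amalgamation class, and Agarwal showed that it has eleven reducts. We prove that the limit of every free amalgamation class in a finite relational language has finitely many reducts, and that this remains true after adding a generic linear order and finitely many constants. This establishes Thomas' conjecture for these structures, in all arities. We also determine the lattice of reducts of the generic digraph with any finite number of directed and undirected edge colours. Agarwal's lattice is a special case.
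\end{abstract}

A reduct of a structure $\cM$ is a structure on the same domain whose relations are $\emptyset$-definable in $\cM$; interdefinable reducts are identified. Thomas conjectured in \cite{tho91} that a countable homogeneous structure in a finite relational language has finitely many reducts.

Most of the evidence comes from classifications of particular structures. These include $(\Q,<)$ (\cite{cam76}), the random and Henson graphs (\cite{tho91}), the random hypergraphs (\cite{tho96}), the random tournament and random edge-coloured graphs (\cite{ben97}), $(\Q,<,0)$ (\cite{jz08}), the generic partial order (\cite{ppp14}), the random ordered graph (\cite{bpp15}) and the Henson graphs with a constant (\cite{pon17}). Agarwal classified the reducts of the generic digraph in \cite{aga16}, and Agarwal and Kompatscher extended this to the Henson digraphs in \cite{ak18}. The conjecture is also known for some general classes, such as the monadically stable structures (\cite{bod24}), the primitive NIP structures of rank one (\cite{sim22}) and structures of slow unlabelled growth (\cite{bod25}). None of these classes contains the random graph or the generic digraph.

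In this paper we prove the conjecture for all free homogeneous structures, with no restriction on the arity, the unary predicates or the forbidden substructures, and with a generic order and constants allowed. For generic coloured digraphs the proof gives the whole lattice of reducts, which unifies the classifications in \cite{aga16} and \cite{ben97}. There is also a linear consequence. Yang, Boja\'{n}czyk and Klin showed in \cite{ybk26} that the permutation modules of generically ordered free homogeneous structures of arity at most two have finite length over any field. Over finite fields, we remove the restriction on the arity.

We use the canonical functions of Bodirsky, Pinsker and Tsankov (\cite{bp11}, \cite{bpt13}), but we do not list their behaviours. Instead we attach to each reduct a compact group of `operators', which generalise switchings, and show that this group has generators of bounded complexity. Three steps have precedents. Passing to the image of a minimal idempotent is close to the construction of cores by Mottet and Pinsker in \cite{mp21}. Correcting a function first away from the constants and then at the constants is the pattern of \cite[Section 5.3]{aga16}. Comparing two embeddings that differ at one point is a non-commutative analogue of the `cogs' used in \cite{ybk26}.

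The paper is organised as follows. Section 1 contains the background, and Section 2 states the two main theorems. Section 3 develops the theory of operators, which accounts for the functions that preserve the order. Section 4 deals with the functions that do not. In Section 5 we prove the finiteness theorem, and in Section 6 the classification for coloured digraphs. Section 7 contains a summary and some questions.

\section{Preliminaries}
\subsection{Notational Conventions}
Throughout, $L$ is a finite relational language and $r\geq 2$ is an upper bound for its arities. Structures $\cM,\cN$ have domains $M,N$. An \emph{ordered structure} is an $L$-structure together with a linear order $<$. We write $A|U$ for the substructure of $A$ on $U$, and $Y+v$ for $Y\cup\{v\}$. If $f$ is an injection from a set $U$ into $A$, the \emph{pullback} $f^*A$ is the structure on $U$ that makes $f$ an embedding. The pointwise stabiliser of $S$ in $\Aut(\cM)$ is $\Aut(\cM,S)$.

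Sets of functions carry the topology of pointwise convergence. The ordered structures on a fixed countable set form a compact space, in which a basic open set prescribes the structure on a finite subset. `Monotone' means increasing or decreasing.

\subsection{Free Homogeneous Structures}
If two $L$-structures $A,B$ agree on the (possibly empty) intersection of their domains, their \emph{free amalgam} $A\cup B$ is obtained by taking the union of the domains and of each relation. A \emph{free amalgamation class} is a class $\cK$ of finite $L$-structures which has a non-empty member and is closed under isomorphisms, substructures and free amalgams. Its Fra\"{i}ss\'{e} limit is called \emph{free homogeneous}. We let $\cK^<$ be the class of all linearly ordered members of $\cK$. The limit of $\cK^<$ is the limit of $\cK$ with a generic order.

The proof will pass to certain subclasses of $\cK^<$.

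\begin{Def}
\begin{enumerate}[(i)]
\item A \emph{sort} is an isomorphism type of one-point members of $\cK$. A \emph{layout} is a non-empty sequence $\lambda=(\Omega_1,\ldots,\Omega_m)$ of disjoint non-empty sets of sorts. The points of a structure whose sort is in $\Omega_i$ form its $i$th \emph{block}.
\item $\cK_\lambda$ consists of the members of $\cK^<$ in which every point lies in a block, and block $i$ precedes block $j$ whenever $i<j$.
\item A \emph{retraction} is an idempotent map $\varepsilon:\cK_\lambda\to\cK_\lambda$ which leaves the domain, the order and the sort of each point unchanged, and which commutes with pullbacks. Its image is called a \emph{retract}.
\end{enumerate}
\end{Def}

Each $\cK_\lambda$ is a retract; in particular $\cK^<$ is one. A retraction is determined by its values on structures with at most $r$ points, so the number of retracts is bounded in terms of $L$.

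Let $\cC$ be a retract, and fix $\lambda$ and $\varepsilon$ for it. Suppose $A,B\in\cC$ have domains $U,V$ and agree on $U\cap V$. Given a linear order on $U\cup V$ which extends both orders and puts the blocks in the right order, let $A\otimes B=\varepsilon(A\cup B,<)$. This is a member of $\cC$ extending $A$ and $B$. The operation is symmetric, commutes with isomorphisms, and satisfies
\begin{equation}\label{local}
(A\otimes B)|t=A|(t\cap U)\otimes B|(t\cap V)\qquad\text{for all }t\subseteq U\cup V.
\end{equation}
In particular $\cC$ has a Fra\"{i}ss\'{e} limit $\cN$. A finite set $S\subset N$ cuts the blocks of $\cN$ into finitely many open intervals, the \emph{gaps} of $S$. The set of \emph{free points} over $S$ is
\[ \Fr(S)=\{x\in N\setminus S:\ \cN|(S+x)=\cN|S\otimes\cN|\{x\}\}. \]

\begin{lem}\label{copies} Let $S\subset N$ be finite.
\begin{enumerate}[(i)]
\item Each gap of $S$ is a dense order without endpoints. Each orbit of $\Aut(\cN,S)$ on $N\setminus S$ is a dense subset of a gap.
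\item For each gap in block $i$ and each sort in $\Omega_i$, the free points of that sort in that gap form one orbit of $\Aut(\cN,S)$.
\item Let $Y\subseteq N\setminus S$. Suppose that for every finite $U\subset Y$, every gap of $U$ contains points $p<q$ with $(p,q)\cap\Fr(S)\subseteq Y$. Then $\cN|Y\cong\cN$.
\end{enumerate}
\end{lem}
\begin{proof}
Parts (i) and (ii) follow from homogeneity, since $\otimes$ lets us put a new point anywhere in its gap.

For (iii) we check the extension property. Let $A\in\cC$ extend $\cN|U$ by one point $x$, where $U\subset Y$ is finite. Choose $p<q$ as in the hypothesis, in the gap of $U$ where $x$ belongs. Form $A\otimes\cN|(U\cup S\cup\{p,q\})$ with $p<x<q$, and embed it in $\cN$ over $U\cup S\cup\{p,q\}$. As $U\cap S=\emptyset$, (\ref{local}) shows that the image of $x$ is free over $S$. So it lies in $Y$.
\end{proof}

The \emph{skeleton} of $\cN$ is the set $N$ with its order and a predicate for each block. It is itself the limit of a retract, in a unary language.

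\subsection{Ramsey Theory}
A class of finite ordered structures is \emph{Ramsey} if for all members $A,B$ there is a member $E$ such that, however the copies of $A$ in $E$ are 2-coloured, there is a copy of $B$ in which all copies of $A$ have the same colour. A topological group is \emph{extremely amenable} if each of its continuous actions on a non-empty compact Hausdorff space has a fixed point. We rely on the following results.

\begin{thm}\label{known}
\begin{enumerate}[(i)]
\item (Ne\v{s}et\v{r}il and R\"{o}dl \cite{nr77}; see also \cite{hn19}.) If $\cK$ is a free amalgamation class, then $\cK^<$ is Ramsey.
\item (\cite{kpt05}, and \cite{bpt13} for the stabilisers.) If $\cN$ is the Fra\"{i}ss\'{e} limit of a Ramsey class of ordered structures and $S\subset N$ is finite, then $\Aut(\cN,S)$ is extremely amenable.
\item (Cameron \cite{cam76}.) Every closed group between $\Aut(\Q,<)$ and $\Sym(\Q)$ is the automorphism group of a relation of arity at most $4$.
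\end{enumerate}
\end{thm}

\begin{lem}\label{fixed}
If $\cN$ is the limit of a retract and $S\subset N$ is finite, then $\Aut(\cN,S)$ is extremely amenable.
\end{lem}
\begin{proof}
We show that the retract $\cC$ is Ramsey. Given $A,B\in\cC$, take a witness $E\in\cK^<$. Delete the points that lie in no block, put the blocks in the right order without changing the order inside them, and apply $\varepsilon$. The result is in $\cC$. No copy of $A$ or $B$ in $E$ has been altered, so the result is still a witness.
\end{proof}

\subsection{Reducts}
The reducts of a countable $\aleph_0$-categorical structure $\cM$ correspond bijectively to the closed groups $G$ with $\Aut(\cM)\leq G\leq\Sym(M)$. We call these groups reducts too.

Let $\cM$ be homogeneous and let $G$ be a reduct. For $A,B$ in the age of $\cM$ with the same domain, write $A\sim B$, and say that they are \emph{equivalent}, if $B=(gj)^*\cM$ for some embedding $j:A\to\cM$ and some $g\in G$. By homogeneity, any embedding $j$ can be used. The relation $\sim$ is an equivalence relation preserved by pullbacks. It records the orbits of $G$ on tuples, so it determines $G$. For infinite structures, $A\sim B$ means that $A|t\sim B|t$ for all finite $t$. Note that equivalent ordered structures may have different orders.

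\section{Defining the Reducts}
We first define the groups that occur for coloured digraphs.

Let $C$ be a finite non-empty set of colours with a map $c\mapsto c^*$ satisfying $c^{**}=c$. A \emph{$C$-digraph} is a set with a function $\chi$ from ordered pairs of distinct points to $C$, such that $\chi(y,x)=\chi(x,y)^*$. Thus the colours fixed by $*$ are undirected, and the others are directed. We let $\cD_C=(D,\chi)$ be the Fra\"{i}ss\'{e} limit of the finite $C$-digraphs. The generic digraph is the case $C=\{0,1,-1\}$ with $c^*=-c$. For $s:C\to C$, define $s^*$ by $s^*(c)=s(c^*)^*$.

\begin{Def}
\begin{enumerate}[(i)]
\item A \emph{congruence} is an equivalence relation $\theta$ on $C$ that is preserved by $*$. We write $\chi_\theta$ for the induced colouring with values in $C/\theta$.
\item A \emph{switching pair} on $C$ is a pair $(H,K)$ of subgroups of $\Sym(C)$ such that for all $s,t\in H$ and $k\in K$,
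\[ st^*=t^*s,\qquad k^*=k,\qquad ksk^{-1}\in H,\qquad ss^*\in K. \]
\item Given a congruence $\theta$ and a switching pair $(H,K)$ on $C/\theta$, we let $G(\theta,H,K)$ be the set of $f\in\Sym(D)$ for which there are $k\in K$ and $\sigma:D\to H$ with
\[ \chi_\theta(f(x),f(y))=k\,\sigma(x)\,\sigma(y)^*\,\big(\chi_\theta(x,y)\big)\qquad\text{for all }x\neq y. \]
\end{enumerate}
\end{Def}

We can now state the main theorems.

\begin{thm}\label{main}
Let $\cK$ be a free amalgamation class in a finite relational language $L$, let $\cM$ be the limit of $\cK^<$, and let $\bar c$ be a finite tuple from $M$. Then $(\cM,\bar c)$ has finitely many reducts. Their number is bounded by a function of $L$ and the length of $\bar c$.
\end{thm}

Remark: The conclusion passes to every reduct of $(\cM,\bar c)$. In particular it holds for the limit of $\cK$ itself, with or without constants.

\begin{thm}\label{lattice}
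The map $(\theta,H,K)\mapsto G(\theta,H,K)$ is a bijection from the triples above to the reducts of $\cD_C$. Moreover, $G(\theta,H,K)\leq G(\theta',H',K')$ if and only if $\theta\subseteq\theta'$ and every element of $H$ (respectively $K$) induces a well-defined permutation of $C/\theta'$ that lies in $H'$ (respectively $K'$).
\end{thm}

\section{Understanding the reducts}
In this section and the next, $\cM$ is the limit of a retract $\cR$, and $G$ is a reduct of $\cM$ with equivalence relation $\sim$. We also fix a retract $\cC\subseteq\cR$, with layout $\lambda=(\Omega_1,\ldots,\Omega_m)$, retraction $\varepsilon$ and limit $\cN$.

\subsection{Operators and cores}
For $V\subseteq N$, let $X(V)$ be the compact set of ordered structures on $V$ which have the same order and the same blocks as $\cN|V$, and whose finite substructures are in $\cC$. For finite $u\subseteq t$, the restriction map $X(t)\to X(u)$ is onto, by $\otimes$.

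\begin{Def}
\begin{enumerate}[(i)]
\item An \emph{operator on $V$} is a family $F$ of maps $F_t:X(t)\to X(t)$, one for each finite $t\subseteq V$, such that
\[ F_t(A)\sim A\quad\text{and}\quad F_t(A)|u=F_u(A|u)\qquad\text{for all }A\in X(t)\text{ and }u\subseteq t. \]
It acts on $X(V)$ by $F(A)|t=F_t(A|t)$. We let $\cT$ be the set of operators on $N$.
\item For a finite set $e$, we say $F$ is \emph{local at $e$} if $F_t$ is the identity whenever $e\not\subseteq t$. We let $\cT_e$ be the set of $F\in\cT$ that are local at $e$. Thus $\cT_\emptyset=\cT$.
\item If $F$ is an operator on $V$ and $\iota:N\to V$ is an embedding of skeletons, we define $F^\iota\in\cT$ by $(F^\iota)_t(\iota^*A)=\iota^*F_{\iota(t)}(A)$, for $A\in X(\iota(t))$.
\item $F\in\cT_e$ is \emph{basic at $e$} if $F^\alpha=F$ for every automorphism $\alpha$ of the skeleton that fixes $e$ pointwise.
\end{enumerate}
\end{Def}

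Example. For digraphs, reversing all edges is basic at $\emptyset$, and reversing the edges at $v$ is basic at $\{v\}$, provided $G$ can perform these operations.

With composition and the product topology, $\cT$ is a compact topological monoid. An element of $\cT$ is determined by its components $F_t$ with $|t|=r$. Our first aim is to choose $\cC$ so that $\cT$ is a group.

\begin{Def}
$\cC$ is \emph{sufficient} if every member of $\cR$ is equivalent to a member of $\cC$. A \emph{core} is a sufficient retract that is minimal under inclusion.
\end{Def}

A core exists, because $\cR$ is sufficient and there are finitely many retracts.

\begin{lem}\label{core} Suppose $\cC$ is a core.
\begin{enumerate}[(i)]
\item $\cT$ is a group.
\item There is no sort $p$ of $\lambda$ such that every member of $\cC$ is equivalent to a member of $\cC$ with no point of sort $p$.
\item There is no partition of an $\Omega_i$ into non-empty sets $\Omega',\Omega''$ such that every member of $\cC$ is equivalent to a member of $\cC$ in which the points with sort in $\Omega'$ precede those with sort in $\Omega''$.
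\end{enumerate}
\end{lem}
\begin{proof}
(i) For each $t$ of size $r$, let $J_t$ be the set of $F\in\cT$ for which the image of $F_t$ has the least possible size. This is a non-empty closed two-sided ideal. Finitely many such ideals have a common element, obtained by multiplying one element from each. So $J=\bigcap_tJ_t$ is non-empty and compact. It is invariant under the automorphisms of the skeleton, so by Lemma \ref{fixed} it contains an operator that is basic at $\emptyset$. The sets $X(t)$ with $|t|=r$ have bounded size, so some power $\eta\in J$ of this operator is idempotent.

Since $\eta$ is basic at $\emptyset$ and the skeleton is homogeneous, $\eta$ defines an idempotent map $\cC\to\cC$ which preserves order and blocks and commutes with pullbacks. Let $\mu$ be obtained from $\lambda$ by keeping only the sorts that $\eta$ fixes. Then $\eta\varepsilon$ is a retraction of $\cK_\mu$ with image $\eta(\cC)$. This retract is sufficient, so it equals $\cC$, and $\eta$ is the identity. As $\eta\in J$, it follows that $F_t$ is a permutation for all $F\in\cT$ and all $t$ of size $r$. Hence some positive power of $F$ is the identity.

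(ii), (iii) Otherwise, let $\mu$ be the layout obtained by removing $p$ or by splitting $\Omega_i$. Then $\varepsilon$ restricts to a retraction of $\cK_\mu$. Its image $\cC\cap\cK_\mu$ is sufficient and is properly contained in $\cC$, a contradiction.
\end{proof}

\textbf{For the rest of Section 3 we assume only that $\cT$ is a group.}

\subsection{The basic operators generate $\cT$}
\begin{lem}\label{generate}
\begin{enumerate}[(i)]
\item If $\gamma\in\cT_e$, then $\gamma_e$ is the identity. Hence $\cT_e$ is trivial when $|e|\geq r$.
\item $\cT$ is generated, as a closed group, by the operators that are basic at sets of size less than $r$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Suppose $\gamma_e(A)=A'\neq A$. Let $F_t(E)=\gamma_t(E)$ if $e\subseteq t$ and $E|e=A$, and let $F_t(E)=E$ otherwise. Because $\gamma$ is local at $e$, $F$ is an operator. But $F_e(A)=F_e(A')$, so $F$ is not invertible, a contradiction. The second statement follows by looking at the components of size $r$.

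(ii) Let $\Delta$ be the closed subgroup that they generate. We show $\cT_e\subseteq\Delta$ by downward induction on $|e|$, starting from (i). So let $|e|<r$, assume $\cT_{e+u}\subseteq\Delta$ for all $u\notin e$, and let $\gamma\in\cT_e$. Given a finite $U\supseteq e$, we must show that $\gamma_U$ lies in the group $\Delta_U=\{\delta_U:\delta\in\Delta\}$.

All embeddings in this proof are embeddings of skeletons that fix $e$ pointwise. The component $(\gamma^\iota)_U$ depends only on $\iota|U$. Call an embedding $\iota:U\to N$ \emph{good} if this component is in $\Delta_U$. We want the inclusion map to be good.

By Lemma \ref{fixed}, the closure of the set of all $\gamma^\alpha$, where $\alpha$ runs over the automorphisms of the skeleton fixing $e$, contains an operator that is basic at $e$. So some embedding is good.

\textbf{Claim.} If $\iota,\iota':U\to N$ differ only at one point $u$, and one of them is good, then so is the other.

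\emph{Proof of Claim.} Say $\iota(u)<\iota'(u)$. Removing the interval $(\iota(u),\iota'(u)]$ from $N$ leaves a copy of the skeleton that contains $\iota(U)$. Extend $\iota$ to an embedding of $N$ into this copy, and extend $\iota'$ to agree with $\iota$ away from $u$. Then $\gamma^\iota$ and $\gamma^{\iota'}$ are local at $e$, and they have the same components on sets not containing $u$. Hence $(\gamma^\iota)^{-1}\gamma^{\iota'}\in\cT_{e+u}\subseteq\Delta$, proving the claim.

Any two embeddings $U\to N$ are connected by one-point changes: each can be turned into their pointwise maximum by raising its values one at a time, from the top point down. So all embeddings are good.
\end{proof}

\subsection{$\cT$ accounts for the order-preserving functions}
We will show that any $B\in X(N)$ equivalent to $\cN$ is obtained from $\cN$ by an operator. The argument first produces operators that are only partly defined, so we begin by extending those.

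Let $V\subseteq N$ be cofinite, let $U\subset V$ be finite and let $A\in X(U)$. A \emph{partial operator on $V$ over $A$} is defined like an operator on $V$, except that $F_t$ is defined only on those $E\in X(t)$ which agree with $A$ on $t\cap U$. Its values need not agree with $A$. Locality is defined as before.

\begin{lem}\label{extend} Let $V,U,A$ be as above and let $e\subseteq U$.
\begin{enumerate}[(i)]
\item Every operator on $V$ that is local at $e$ extends to an element of $\cT_e$.
\item Every partial operator on $V$ over $A$ that is local at $e$ extends to an element of $\cT_e$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $F$ be the operator. For each finite $t$ with $e\subseteq t\subset V$ there is an embedding of skeletons $\iota:N\to V$ fixing $t$ pointwise. Then $F^\iota\in\cT_e$ agrees with $F$ on the subsets of $t$. The result follows by compactness.

(ii) Let $F$ be the partial operator. List the sets $d$ with $e\subseteq d\subseteq U$ as $d_1,\ldots,d_n$, in order of non-decreasing size. For $i=0,\ldots,n$ we find $\delta_i\in\cT_e$ such that $(\delta_iF)_t$ is the identity on its domain whenever $t\cap U\notin\{d_{i+1},\ldots,d_n\}$. Then $\delta_n^{-1}$ extends $F$.

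Take $\delta_0=1$. Given $\delta_{i-1}$, put $d=d_i$ and $F'=\delta_{i-1}F$. For finite $t\subset(V\setminus U)\cup d$ and $E\in X(t)$, define
\[ F''_t(E)=\begin{cases}F'_t(E)&\text{if }d\subseteq t\text{ and }E|d=A|d,\\ E&\text{otherwise.}\end{cases} \]
By the inductive hypothesis, $F'_u$ is the identity whenever $u\cap U\subsetneq d$. So $F''$ commutes with restrictions, and it is an operator on $(V\setminus U)\cup d$ that is local at $d$. By (i) it extends to some $\eta\in\cT_d\subseteq\cT_e$.

Let $\delta_i=\eta^{-1}\delta_{i-1}$. If $t\cap U=d$, then $(\delta_iF)_t$ is the identity by construction. The sets $t$ dealt with earlier do not contain $d$, so $\eta$ has no effect on them.
\end{proof}

\begin{lem}\label{key}
If $B\in X(N)$ and $B\sim\cN$, then $B=\gamma(\cN)$ for some $\gamma\in\cT$.
\end{lem}
\begin{proof}
By compactness it is enough to show, for each finite $S\subset N$, that $B|S$ and $\cN|S$ are in the same orbit of $\cT$ on $X(S)$. List the subsets of $S$ as $e_1,\ldots,e_n$, in order of non-decreasing size. Let $Z_i$ be the set of $B'\in X(N)$ such that:
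\begin{itemize}
\item $B'\sim\cN$;
\item $B'|S$ is in the $\cT$-orbit of $B|S$;
\item $B'|t=\cN|t$ for all finite $t$ with $t\cap S\in\{e_1,\ldots,e_i\}$.
\end{itemize}
We have $B\in Z_0$, and it suffices to show that $Z_n$ is non-empty. So assume $Z_{i-1}$ is non-empty, and let $e=e_i$ and $V=(N\setminus S)\cup e$.

The set $Z_{i-1}$ is compact and invariant under pullback by $\Aut(\cN,S)$. By Lemma \ref{fixed} it has a fixed point $B'$. For finite $t\supseteq S$ and $E\in X(t)$ with $E|S=\cN|S$, let $\beta(E)=j^*B'$, where $j:E\to\cN$ is an embedding that fixes $S$ pointwise. By homogeneity and the invariance of $B'$, this does not depend on $j$. Thus $\beta$ commutes with restriction to sets containing $S$. Also $\beta(E)\in X(t)$, $\beta(E)\sim E$, and
\begin{equation}\label{earlier}
\beta(E)|u=E|u\qquad\text{whenever }u\subseteq t\text{ and }u\cap S\subsetneq e.
\end{equation}

\textbf{Claim.} For each finite $U$ with $e\subseteq U\subset V$, there is $\gamma\in\cT_e$ with $\gamma(\cN)|U=B'|U$.

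\emph{Proof of Claim.} The value of $\beta$ may depend on the points of $S\setminus e$, which are not in $V$. We use $\otimes$ to supply these points in a uniform way. Let $t\subset V$ be finite and let $E\in X(t)$ agree with $\cN$ on $t\cap U$. If $e\not\subseteq t$, put $F_t(E)=E$. If $e\subseteq t$, put
\[ E^+=E\otimes\cN|\big((t\cap U)\cup S\big)\in X(t\cup S),\qquad F_t(E)=\beta(E^+)|t. \]
Here the order is that of $\cN$. The two factors overlap in $t\cap U$, where they agree, so $E^+$ is defined. Clearly $F_t(E)\sim E$.

We check that $F$ commutes with restriction from $t\supseteq e$ to $u\subseteq t$. If $e\not\subseteq u$, this is (\ref{earlier}). If $e\subseteq u$, then $t\cap(u\cup S)=u$, so (\ref{local}) gives $E^+|(u\cup S)=(E|u)^+$, and hence $F_t(E)|u=F_u(E|u)$.

So $F$ is a partial operator on $V$ over $\cN|U$, local at $e$. Since $(\cN|U)^+=\cN|(U\cup S)$, we have $F_U(\cN|U)=B'|U$. Lemma \ref{extend} (ii) now proves the claim.

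By the claim and compactness, some $\gamma\in\cT_e$ satisfies $\gamma(\cN)|V=B'|V$. Then $\gamma^{-1}(B')\in Z_i$. Indeed, a set $t$ with $t\cap S=e$ lies in $V$. A set $t$ with $t\cap S\in\{e_1,\ldots,e_{i-1}\}$ does not contain $e$, so $\gamma$ has no effect on it.
\end{proof}

\section{Restoring the order}
Throughout this section $\cC$ is a core. We show that functions with at most three parameters suffice to undo any change of the order.

\subsection{Canonical functions}
\begin{Def}
\begin{enumerate}[(i)]
\item $\Sigma$ is the closed monoid of injections $f:N\to N$ with $f^*\cN\sim\cN$.
\item $f\in\Sigma$ is \emph{canonical over} a finite set $S$ if $f^*\cN$ is invariant under $\Aut(\cN,S)$. In other words, the type of $f(\bar a)$ depends only on the type of $\bar a$ over $S$.
\item $\Sigma_0$ is the closed submonoid of $\Sigma$ generated by the functions that are canonical over a set of size at most $3$. It contains $\Aut(\cN)$.
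\end{enumerate}
\end{Def}

The set $\{g^*\cN:g\in\Sigma_0\}$ is compact. Indeed, a structure in its closure embeds in $\cN$, and by homogeneity the embedding is a limit of functions $\alpha g$ with $\alpha\in\Aut(\cN)$ and $g\in\Sigma_0$. The same holds for $\Sigma$. This has two consequences.
\begin{itemize}
\item To find $g\in\Sigma_0$ such that $gf$ preserves order and blocks, or order and sorts, on a set $Y$, it is enough to do so for each finite subset of $Y$.
\item By Lemma \ref{fixed}, for $f\in\Sigma$ and finite $S$ there is $f'\in\Sigma$, canonical over $S$, with $f'^*\cN$ in the closure of $\{(f\alpha)^*\cN:\alpha\in\Aut(\cN,S)\}$. We call $f'$ a \emph{canonisation} of $f$ over $S$.
\end{itemize}

Two subsets of $N$ are \emph{separated} if one lies entirely below the other. A \emph{section} over $S$ is obtained by choosing one gap of $S$ in each block and taking the free points in the chosen gaps. By Lemma \ref{copies} (iii), every section is a copy of $\cN$, and so is $\Fr(S)$.

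\begin{lem}\label{gaps}
Let $f\in\Sigma$ be canonical over $S$. Then $f$ is monotone on $\Fr(S)\cap I$ for each gap $I$, and these sets have pairwise separated images. There is a permutation $\pi$ such that $f$ maps the free points of block $i$ into block $\pi(i)$.
\end{lem}
\begin{proof}
In this proof, `orbit' means an orbit of $\Aut(\cN,S)$ on $N\setminus S$.

\textbf{Claim 1.} $f$ is monotone on each orbit $O$.

\emph{Proof of Claim 1.} Given $x<y$ in $O$, choose $z\in O$ with $x<z<y$ and
\[ \cN|(S\cup\{x,y,z\})=\cN|(S\cup\{x,y\})\otimes\cN|(S+z). \]
By (\ref{local}), the pairs $(x,z)$ and $(z,y)$ have the same type over $S$, and this type depends only on $O$. If $f$ preserves the order on pairs of this type, then $f(x)<f(y)$. Otherwise $f(x)>f(y)$.

Call two orbits \emph{linked} if they lie in the same gap and $f$ is monotone on their union. By Claim 1 and density, this is an equivalence relation.

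\textbf{Claim 2.} If $O$ and $O'$ are not linked, then $f(O)$ and $f(O')$ are separated.

\emph{Proof of Claim 2.} For $y\in O'$, the set $\{x\in O:f(x)<f(y)\}$ is convex in $O$ and invariant under $\Aut(\cN,S+y)$. By Lemma \ref{copies} (i), it is the intersection of $O$ with a union of gaps of $S+y$. So either it is $\emptyset$ or $O$, or the two orbits share a gap and it is $\{x\in O:x<y\}$ or $\{x\in O:x>y\}$. As $f$ is canonical, the same case holds for all $y\in O'$. In the last two cases the orbits are linked, by density. In the first two the images are separated.

Now let $Y$ be a section over $S$. It is a copy of $\cN$ and consists of one orbit for each sort. So $f|Y$ induces a map on sorts, which is a permutation by Lemma \ref{core} (ii). By Claim 2 and Lemma \ref{core} (iii), the orbits in $Y$ that are sent into a given block are all linked. In particular they come from a single block. Every block arises in this way, so by counting $f|Y$ permutes the blocks and is monotone on each of them.

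Changing the chosen gap in one block does not affect where the other blocks go, so it does not affect the permutation of the blocks. This gives $\pi$. Orbits in different gaps are never linked, so Claim 2 gives the separation.
\end{proof}

\subsection{Correcting a function on the free points}
\begin{lem}\label{free}
Let $f\in\Sigma$ be canonical over $S$. Then there is $g\in\Sigma_0$ such that $gf$ preserves order and sorts on $\Fr(S)$.
\end{lem}
\begin{proof}
We compose $f$ with elements of $\Sigma_0$ in three steps.

\underline{Step 1: the blocks.} Fix a section $Y$ over $S$ and an isomorphism $j:\cN\to\cN|Y$. Let $f'\in\Sigma_0$ be a canonisation of $fj$ over $\emptyset$. It permutes the blocks, and preserves or reverses each of them, exactly as $f|Y$ does. So after composing $f$ with a suitable power of $f'$, we may assume that $f$ preserves blocks on $\Fr(S)$ and preserves the order on $Y$. It is still canonical over $S$.

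\underline{Step 2: the order.} An injection between linear orders has a \emph{pattern} on each set of size $n$: the permutation of $\{1,\ldots,n\}$ that sends the position of a point to the position of its image. Fix a block $i$. Let $\Pi_n$ be the set of permutations $w$ with the following property. For every finite $A\subset N$ with $n$ points in block $i$, some $g\in\Sigma_0$ preserves blocks on $A$, has pattern $w$ on those $n$ points, and preserves the order on the rest of $A$. The set $\Pi_n$ contains the identity and is closed under composition, so it is a group.

Let $J$ be a set of gaps $I_1<\cdots<I_k$ of $S$ in block $i$, where $1\leq k\leq 4$. Choose $s_l\in\Fr(S)\cap I_l$ for $l<k$. Let $Y_J$ agree with $Y$ outside block $i$, and let its part in block $i$ be
\[ \bigcup_{l<k}\{x\in\Fr(S)\cap I_l:x\leq s_l\}\ \cup\ (\Fr(S)\cap I_k). \]
By Lemma \ref{copies} (iii) there is an isomorphism $j_J:\cN\to\cN|Y_J$. Let $f_J\in\Sigma_0$ be a canonisation of $fj_J$ over the $k-1$ points $j_J^{-1}(s_l)$. It preserves blocks, and preserves the order outside block $i$. It rearranges and reverses its $k$ gaps in block $i$ just as $f$ does the sets $\Fr(S)\cap I_l$. Using an automorphism, we can distribute the points of $A$ in block $i$ among these $k$ gaps in any way that respects their order. Hence all $n$-point patterns of $f$ on $\Fr(S)\cap\bigcup J$ belong to $\Pi_n$.

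By Lemma \ref{gaps}, there is $\phi\in\Sym(\Q)$ with exactly the patterns that $f$ has on the free points of block $i$. To obtain it, cut $\Q$ at irrational points into one interval for each gap, then rearrange and reverse the intervals as $f$ does. In the same way, choose $\phi_J\in\Sym(\Q)$ with the patterns of $f$ on $\Fr(S)\cap\bigcup J$. Let $\Phi$ be the closed group generated by $\Aut(\Q,<)$ and all the $\phi_J$. Since $\Pi_n$ is a group, it contains the $n$-point patterns of all elements of $\Phi$.

Every pattern of $\phi$ on at most four points is a pattern of some $\phi_J$. So $\phi\in\Phi$, by Theorem \ref{known} (iii). Therefore $\Pi_n$ contains all $n$-point patterns of $f$ on the free points of block $i$, and also their inverses. We can thus restore the order on any finite subset of $\Fr(S)$, one block at a time. By compactness we may now assume that $f$ preserves blocks and order on $\Fr(S)$. We no longer need $f$ to be canonical.

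\underline{Step 3: the sorts.} For $\gamma\in\cT$ and $x$ in block $i$, the component $\gamma_{\{x\}}$ is a permutation of $\Omega_i$. The operators for which this permutation depends only on $i$ form a closed subgroup. It contains the operators that are basic at $\emptyset$. By Lemma \ref{generate} (i) it also contains $\cT_e$ for every non-empty $e$. So it is all of $\cT$, by Lemma \ref{generate} (ii).

Let $j':\cN\to\cN|\Fr(S)$ be an isomorphism. By Lemma \ref{key}, $(fj')^*\cN=\gamma(\cN)$ for some $\gamma\in\cT$. Hence $fj'$ induces a permutation of the sorts. A canonisation of $fj'$ over $\emptyset$ lies in $\Sigma_0$, preserves the order and induces the same permutation. Composing $f$ with a suitable power of it finishes the proof.
\end{proof}

\subsection{Correcting a function everywhere}
Call a block \emph{loose} if the following holds. For every finite $A\subset N$ and every linear ordering of the points of $A$ in that block, some $g\in\Sigma_0$ puts these points in that ordering, preserves the order on the rest of $A$, and preserves sorts on $A$.

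\begin{lem}\label{onepoint}
Suppose $f\in\Sigma$ preserves order and sorts on $N\setminus\{a\}$. Then $f$ preserves the sort of $a$. Moreover, either $f$ preserves the order or the block of $a$ is loose.
\end{lem}
\begin{proof}
Let $p$ be the sort of $a$. By homogeneity, $f$ can be applied with any point of sort $p$ in the role of $a$. If $f(a)$ had another sort, repeated applications would remove the sort $p$ from any finite set. This contradicts Lemma \ref{core} (ii).

Suppose that $a<b$ and $f(a)>f(b)$; the other case is symmetric. Then $b$ is in the block of $a$. Deleting the points $x\geq b$ of this block leaves a copy of $\cN$, by Lemma \ref{copies} (iii). Restricting to this copy, we may assume that $f$ sends $a$ above the images of all other points of its block. After canonising over $\{a\}$, we may also assume that $f\in\Sigma_0$.

Apply $f$ in turn at each point of sort $p$ in a finite set. This moves these points to the top of their block, in any ordering we choose, and leaves the sorts and the rest of the order unchanged. By Lemma \ref{core} (iii), $p$ is the only sort in its block. So the block is loose.
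\end{proof}

\begin{lem}\label{straighten}
Let $f\in\Sigma$ be canonical over $S$. Then there is $g\in\Sigma_0$ such that $gf$ preserves order and sorts on $N$.
\end{lem}
\begin{proof}
Let $Y_0=\Fr(S)$, $Y_1=N\setminus S$ and $Y_2=N$. Lemma \ref{free} corrects $f$ on $Y_0$. Suppose $l\in\{0,1\}$ and $f'\in\Sigma$ preserves order and sorts on $Y_l$. We show that $f'$ can be corrected on $Y_{l+1}$.

For each $v\in Y_{l+1}\setminus Y_l$, the set $Y_l+v$ is a copy of $\cN$. This follows from Lemma \ref{copies} (iii), applied to $S$ if $l=0$ and to $S\setminus\{v\}$ if $l=1$. By Lemma \ref{onepoint}, $f'$ preserves the sort of $v$, and it preserves the order on $Y_l+v$ unless the block of $v$ is loose. Since $Y_l$ is dense, $f'$ preserves the order on $Y_{l+1}$ in every block that is not loose. The order in the loose blocks can be restored on any finite set by an element of $\Sigma_0$. By compactness it can be restored on all of $Y_{l+1}$.
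\end{proof}

\section{There are finitely many reducts}
We treat the case without constants first.

\begin{thm}\label{retract}
If $\cM$ is the limit of a retract $\cR$, then the number of reducts of $\cM$ is bounded by a function of $L$.
\end{thm}
\begin{proof}
Fix a limit for each retract. To a reduct $G$ we attach four objects.
\begin{enumerate}[(a)]
\item A core $\cC$, with its limit $\cN$.
\item An $\Aut(\cM)$-invariant ordered structure $\cM'$ on $M$ such that $\cM'\sim\cM$ and all finite substructures of $\cM'$ are in $\cC$. Structures with the last two properties exist by sufficiency and compactness, and Lemma \ref{fixed} gives an invariant one.
\item The group $\cT$.
\item The monoid $\Sigma_0$.
\end{enumerate}

\textbf{Claim 1.} The number of possibilities for these objects is bounded in terms of $L$.

\emph{Proof of Claim 1.} We have seen this for (a). For (b), each relation of $\cM'$ is a union of orbits of $\Aut(\cM)$ on tuples of length at most $r$.

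For (c), there are boundedly many sets $e$ of size less than $r$, up to automorphisms of the skeleton. An operator that is basic at $e$ is determined by one self-map of $X(t)$ for each of the boundedly many orbits of $r$-sets $t$ over $e$. So the basic operators come, up to automorphisms of the skeleton, from a list of bounded length that does not depend on $G$. The group $\cT$ is invariant under these automorphisms. By Lemma \ref{generate}, it is determined by the members of the list that it contains.

For (d), there are boundedly many sets $S$ of size at most $3$ up to $\Aut(\cN)$, and boundedly many $\Aut(\cN,S)$-invariant ordered structures on $N$ for each. The generators of $\Sigma_0$ are determined once we know which of these structures are equivalent to $\cN$.

\textbf{Claim 2.} The four objects determine $G$.

\emph{Proof of Claim 2.} Let $\equiv$ be the smallest equivalence relation on $\cR$ that is preserved by pullbacks and contains all pairs
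\[ (\cM|t,\ \cM'|t),\qquad(\cN|t,\ \gamma(\cN)|t),\qquad(\cN|t,\ (g^*\cN)|t), \]
where $t$ is finite, $\gamma\in\cT$ and $g\in\Sigma_0$. It depends only on the four objects and is contained in $\sim$. We show that it equals $\sim$.

Let $A\sim B$. Using pairs of the first kind we may assume that $A\in\cC$, and then that $A=\cN|S$ for a finite $S$. Choose an embedding $j:\cN\to\cM$ and $h\in G$ with $B=((hj)^*\cM)|S$. The structure $(hj)^*\cM'$ is equivalent to $\cN$ and embeds in $\cN$, so it is $f^*\cN$ for some $f\in\Sigma$. Thus $B\equiv(f^*\cN)|S$.

Replace $f$ by a canonisation over $S$, which does not change $(f^*\cN)|S$. By Lemma \ref{straighten} there is $g\in\Sigma_0$ with $(gf)^*\cN\in X(N)$. By Lemma \ref{key}, $(gf)^*\cN=\gamma(\cN)$ for some $\gamma\in\cT$. Hence
\[ B\equiv(f^*\cN)|S\equiv((gf)^*\cN)|S=\gamma(\cN)|S\equiv A.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
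Let $G$ be a reduct of $(\cM,\bar c)$, and let $G_{\bar c}$ be the pointwise stabiliser of $\bar c$ in $G$.

We first bound the possibilities for $G_{\bar c}$. Equip $M\setminus\bar c$ with a predicate for each gap of $\bar c$, the relations of $L$, and all relations obtained from these by filling some but not all places with entries of $\bar c$. The age $\cK'$ of this structure is a free amalgamation class, since we can amalgamate freely over $\bar c$. With the order added, the structure is the limit of $\cK'_\lambda$, where $\lambda$ groups the sorts according to their gaps. Its automorphism group is the restriction of $\Aut(\cM,\bar c)$. So $G_{\bar c}$ acts on $M\setminus\bar c$ as one of its reducts, and Theorem \ref{retract} applies.

Next we recover $G$ from $G_{\bar c}$ and a bounded amount of further data. Fix representatives for the orbits of $\Aut(\cM,\bar c)$ on tuples of the same length as $\bar c$. Let $P$ be the set of representatives in the $G$-orbit of $\bar c$. For $\bar d\in P$, choose $g_{\bar d}\in G$ with $g_{\bar d}(\bar d)=\bar c$. By Lemma \ref{fixed}, there is an $\Aut(\cM,\bar c\bar d)$-invariant structure $\cM_{\bar d}$ in the closure of
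\[ \{(g_{\bar d}\alpha)^*\cM:\alpha\in\Aut(\cM,\bar c\bar d)\}. \]
There are boundedly many possibilities for $P$ and the $\cM_{\bar d}$, so the following claim completes the proof.

\textbf{Claim.} Tuples $\bar a,\bar b$ are in the same $G$-orbit if and only if there are $\bar d\in P$, $\bar a'$ in the $\Aut(\cM,\bar c)$-orbit of $\bar a$, and $\bar b'$ in the $G_{\bar c}$-orbit of $\bar b$, such that $\bar d\bar a'\mapsto\bar c\bar b'$ is a partial isomorphism from $\cM_{\bar d}$ to $\cM$.

\emph{Proof of Claim.} The condition is sufficient because $\cM_{\bar d}\sim\cM$. Conversely, let $h\in G$ map $\bar a$ to $\bar b$. Choose $\beta\in\Aut(\cM,\bar c)$ with $\bar d=\beta h^{-1}(\bar c)\in P$, and let $\bar a'=\beta(\bar a)$. Choose $\alpha\in\Aut(\cM,\bar c\bar d)$ such that $(g_{\bar d}\alpha)^*\cM$ and $\cM_{\bar d}$ agree on $\bar d\bar a'$, and let $\bar b'=g_{\bar d}\alpha(\bar a')$. Then $g_{\bar d}\alpha\beta h^{-1}$ fixes $\bar c$ and maps $\bar b$ to $\bar b'$, as required.
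\end{proof}

Evans observed that Thomas' conjecture implies finite length for permutation modules over finite fields (see the introduction of \cite{ybk26}). This implication can be carried out within free amalgamation classes.

\begin{cor}
Let $\cM$ be the limit of $\cK^<$, let $\mathbb F$ be a finite field and let $n\geq1$. Then the vector space over $\mathbb F$ with basis $M^n$ has finitely many $\Aut(\cM)$-invariant subspaces.
\end{cor}
\begin{proof}
Taking annihilators, it suffices to count the closed invariant subspaces $W$ of $\mathbb F^{M^n}$. Let $\cK'$ be the class of members of $\cK$ equipped with an $\mathbb F$-valued function on $n$-tuples, coded by one relation for each non-zero value. This is a free amalgamation class. Call $\tau\in\mathbb F^{M^n}$ generic if $(\cM,\tau)$ is a limit of $(\cK')^<$. Each instance of the extension property is a dense open condition, so the generic $\tau$ form a comeagre set. Any two of them differ by an automorphism of $\cM$.

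Fix a generic $\tau$. Then $G_W=\{g\in\Aut(\cM):\tau g-\tau\in W\}$ is a reduct of $(\cM,\tau)$. Given $\phi\in W$, the Baire category theorem provides $a,b\in\Aut(\cM)$ with $\tau a+\phi=\tau b$. Then $ba^{-1}\in G_W$. Hence
\[ W=\{(\tau g-\tau)a:g\in G_W,\ a\in\Aut(\cM)\}. \]
So $G_W$ determines $W$, and Theorem \ref{main} applies.
\end{proof}

\section{The lattice of reducts of $\cD_C$}
In this section we prove Theorem \ref{lattice}. The proof uses Section 3 but not Section 4.

By the extension property, $(D,\chi_\theta)\cong\cD_{C/\theta}$. Given a switching pair $(H,K)$ on $C/\theta$, let $\cW(H,K)$ be the set of families $w=(w_{xy})_{x\neq y}$ of the form $w_{xy}=k\sigma(x)\sigma(y)^*$, with $k\in K$ and $\sigma:D\to H$. The axioms for a switching pair show that $w_{yx}=w_{xy}^*$, and that $\cW(H,K)$ is a compact group under pointwise composition. It is invariant under $\Sym(D)$, and it acts on colourings one pair at a time. By definition, $f\in G(\theta,H,K)$ if and only if $f^*\chi_\theta\in\cW(H,K)\chi_\theta$. It follows that $G(\theta,H,K)$ is a reduct.

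Two kinds of family are needed. \emph{Switching by $s$ at $v$} has $w_{vx}=s$ and $w_{xv}=s^*$ for all $x\neq v$, and is the identity elsewhere. \emph{Recolouring by $k$}, where $k=k^*$, has $w_{xy}=k$ for all $x\neq y$. When $s$ and $k$ are permutations, both operations preserve the extension property. So their effect on $\chi_\theta$ is that of a permutation of $D$.

For any reduct $G$, let $c\mathrel{\theta_G}d$ mean that, in every finite $C$-digraph, changing the colour of one pair from $c$ to $d$ gives an equivalent $C$-digraph. (The reverse pair changes from $c^*$ to $d^*$.) This is a congruence.

\subsection{The groups $G(\theta,H,K)$ are distinct}
\begin{lem}\label{rigid}
Let $w\in\cW(H,K)$, let $l\in\Sym(C/\theta)$ and let $Z\subset D$ be finite. Suppose $w_{xy}(\chi_\theta(x,y))=l(\chi_\theta(x,y))$ for all distinct $x,y\notin Z$. Then $l\in K$, and $w$ can be written with $k=l$ and with $\sigma$ trivial outside $Z$.
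\end{lem}
\begin{proof}
Write $w_{xy}=k\sigma(x)\sigma(y)^*$. Types in this proof are non-algebraic 1-types of $(D,\chi_\theta)$ over finite sets. There are $s\in H$ and a type $p$, over $U$ say, such that every extension of $p$ is realised by some $z\notin Z$ with $\sigma(z)=s$. Otherwise we could exclude the elements of $H$ one at a time and reach a type with no realisation outside $Z$. Replacing $k$ by $kss^*$ and $\sigma$ by $s^{-1}\sigma$, we may assume that $s=1$.

So for every $x\notin U$ and every colour, there is $z\notin Z$ with $\sigma(z)=1$ such that $(x,z)$ has that colour. Taking for $x$ a realisation of $p$ outside $Z$ with $\sigma(x)=1$, we get $k=l$. Taking any $x\notin U\cup Z$, we then get $\sigma(x)=1$. Finally, a point $x\in U\setminus Z$ is joined in every colour to points outside $U\cup Z$, so again $\sigma(x)=1$.
\end{proof}

\begin{lem}\label{recover} Let $G=G(\theta,H,K)$.
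\begin{enumerate}[(i)]
\item $\theta_G=\theta$.
\item A permutation of $D$ that acts on $\chi_\theta$ as a switching by $s$ is in $G$ if and only if $s\in H$.
\item A permutation of $D$ that acts on $\chi_\theta$ as a recolouring by $l$ is in $G$ if and only if $l\in K$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Since $\Aut(D,\chi_\theta)\leq G$, we have $\theta\subseteq\theta_G$. Suppose $c\mathrel{\theta_G}d$, and obtain $\chi'$ from $\chi$ by changing one pair $(u,v)$ from $c$ to $d$. By compactness, $\chi'_\theta=w\chi_\theta$ for some $w\in\cW(H,K)$. By Lemma \ref{rigid} with $Z=\{u\}$ and $l=1$, $w$ is a switching at $u$. It fixes the colour of $(u,y)$ for all $y\neq u,v$, so it is trivial. Hence $c\mathrel\theta d$.

For (ii) and (iii), apply Lemma \ref{rigid} with $Z$ a single point and with $Z=\emptyset$, respectively.
\end{proof}

\subsection{There are no other reducts}
\begin{lem}\label{onto}
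Every reduct $G$ of $\cD_C$ has the form $G(\theta,H,K)$.
\end{lem}
\begin{proof}
Let $\theta=\theta_G$. Changing one pair at a time shows that $\Aut(D,\chi_\theta)\leq G$. Replacing $C$ by $C/\theta$, we may assume that $\theta_G$ is equality.

Regard an ordered $C$-digraph as an ordered edge-coloured graph, by giving $\{x,y\}$ the colour $\chi(x,y)$ when $x<y$ and treating one colour as the absence of an edge. The finite ordered $C$-digraphs then form a class $\cK^<$ with $r=2$. Its limit is $(D,\chi,<)$, for a generic order $<$. We apply Section 3 with $\cC=\cR=\cK^<$.

An operator is now a family of maps $w_{xy}:C\to C$, with $w_{yx}=w_{xy}^*$, that sends each $C$-digraph on a finite subset of $D$ to an equivalent one. This condition does not involve the order. So $(w_{\iota(x)\iota(y)})$ is again an operator, for every injection $\iota:D\to D$. If $w_{xy}(c)=w_{xy}(d)$, then $c\mathrel{\theta_G}d$. Hence every $w_{xy}$ is a permutation, and $\cT$ is a group. By Lemma \ref{generate} (i),
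\begin{equation}\label{onepair}
\text{two operators that agree outside one unordered pair are equal.}
\end{equation}
We use this to identify the basic operators.

Case 1: $w$ is basic at $\emptyset$. Then $w_{xy}=k$ for $x<y$ and $w_{xy}=k^*$ for $x>y$, for some $k$. Take $a<b$, let $\iota$ be an injection with image $D\setminus(a,b)$, and let $\iota'$ be $\iota$ followed by the transposition of $a$ and $b$. The two resulting operators agree outside one pair, so $k=k^*$ by (\ref{onepair}). Thus $w$ is a recolouring.

Case 2: $w$ is basic at $\{v\}$. Then $w_{vx}=s$ for $x>v$ and $w_{vx}=s'$ for $x<v$, for some $s,s'$. Take two injections that fix $v$ and differ only at one point, which they send to different sides of $v$. By (\ref{onepair}), $s=s'$. Thus $w$ is a switching.

Let $H$ be the group of those $s$ for which switching by $s$ at some (equivalently, any) point is in $\cT$. Let $K$ be the group of those $k=k^*$ for which recolouring by $k$ is in $\cT$. The commutator of switchings at distinct points $u,v$ is local at $\{u,v\}$, so it is trivial. This gives $st^*=t^*s$ for $s,t\in H$. Conjugating a switching by a recolouring shows that $K$ normalises $H$. Switching by $s$ at every point is a limit of elements of $\cT$, so $ss^*\in K$. Hence $(H,K)$ is a switching pair.

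Now $\cW(H,K)$ is a closed subgroup of $\cT$ containing all the basic operators. By Lemma \ref{generate} it equals $\cT$. A permutation $f$ is in $G$ if and only if $f^*\chi\sim\chi$. By Lemma \ref{key}, applied to $(D,f^*\chi,<)$, this holds if and only if $f^*\chi\in\cW(H,K)\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lattice}]
The map is injective by Lemma \ref{recover} and surjective by Lemma \ref{onto}. The stated condition for inclusion is sufficient, by the definition of the groups.

Conversely, suppose $G(\theta,H,K)\leq G'=G(\theta',H',K')$. Then $\theta\subseteq\theta'$ by Lemma \ref{recover} (i). Let $s\in H$, and let $c,d\in C/\theta$ lie in the same class of $\theta'$. On a finite set, $G'$ can change a single pair $(u,v)$ from $s(c)$ to $s(d)$: switch by $s^{-1}$ at $u$, change $c$ to $d$, and switch back. So $s$ induces a permutation of $C/\theta'$, and this lies in $H'$ by Lemma \ref{recover} (ii). The argument for $K$ is the same, with recolourings in place of switchings.
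\end{proof}

\textbf{Example.} We recover the main theorem of \cite{aga16}. Let $C=\{0,1,-1\}$ with $c^*=-c$. There are three congruences.
\begin{itemize}
\item For equality, $H$ can be trivial, $\langle *\rangle$ or cyclic of order $3$, and in each case $K$ can be trivial or $\langle *\rangle$. In the notation of \cite{aga16}, this gives $\Aut(D,E)$, $\langle-\rangle$, $\langle sw\rangle$, $\langle sw,-\rangle$, $\langle rot\rangle$ and $\langle -,rot\rangle$.
\item Identifying $1$ with $-1$ leaves two undirected colours, and $H,K$ can be any subgroups of $\Sym(2)$. This gives the four reducts of the random graph other than $\Sym(D)$.
\item Identifying all colours gives $\Sym(D)$.
\end{itemize}

\section{Summary and Open Questions}
The proof of Theorem \ref{main} has four parts. Passing to a core makes every operator invertible (Lemma \ref{core}). The operators account for all order-preserving functions that respect the blocks (Lemma \ref{key}), and they are generated by operators with fewer than $r$ parameters (Lemma \ref{generate}). Changes of the order can be undone by functions with at most three parameters (Lemma \ref{straighten}). Finally, constants are handled by passing to their stabiliser. For coloured digraphs the basic operators are just the switchings and recolourings, and this gives Theorem \ref{lattice}.

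Our results do not settle Thomas' conjecture in general. We end with three more specific questions.
\begin{itemize}
\item Can (\ref{local}) be weakened? It fails for the usual amalgamation of partial orders and of metric spaces, where the relation between two new points depends on the whole base. Its essential use is in the claim in Lemma \ref{key}.
\item Does Theorem \ref{main} hold with several independent generic orders?
\item If $\cK$ is given by finitely many forbidden substructures, can the lattice of reducts of its limit be computed from them?
\end{itemize}

\end{document}
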